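# Non-integral exceptional Dehn surgeries on n-bridge knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for each $n$, only finitely many hyperbolic knots of bridge number at most $n$ have a non-integral Seifert fibered surgery. Thus, with finitely many exceptions in each bridge number, the non-integral exceptional surgeries are the toroidal surgeries of Eudave-Muñoz.

## 1. Introduction

Let $K$ be a hyperbolic knot in $S^3$ with meridian $\mu$, and let $K(\alpha)$ be the result of Dehn surgery along a slope $\alpha\neq\mu$. The surgery is *exceptional* if $K(\alpha)$ is not hyperbolic. By geometrization, $K(\alpha)$ is then reducible, toroidal, or a *small Seifert fibered space*, one that fibers over the sphere with at most three singular fibers. The surgery is *non-integral* if the intersection number $\Delta(\alpha,\mu)$ is at least $2$.

Gordon and Luecke proved that a non-integral surgery is never reducible [GL1]. They also proved that the non-integral toroidal surgeries are exactly the half-integral ones found by Eudave-Muñoz [EM, GL4]. Gordon conjectured that there are no other non-integral exceptional surgeries, that is, that small Seifert fibered surgeries on hyperbolic knots are integral. See the survey [Go2].

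For 2-bridge knots the conjecture follows from the classification of Brittenham and Wu [BW]. It holds for arborescent and alternating knots by work of several authors, completed by Ichihara and Masai [IM]. Miyazaki and Motegi [MM] proved it when a fiber of $K(\alpha)$ is unknotted in $S^3$, and Baker, Gordon and Luecke [BGL] bounded the tunnel number of a counterexample.

In this paper we pass from bridge number two to an arbitrary bridge number, at the cost of finitely many exceptions. If $c$ is an unknot disjoint from $K$, the knots obtained from $K$ by $1/k$ surgeries on $c$, $k\in\mathbb Z$, form a *twist family*.

**Theorem 1.1.** *Let $\mathcal K_n$ be the set of hyperbolic knots of bridge number at most $n$ that have a non-integral exceptional surgery.*

*(1) The complements of the knots in $\mathcal K_n$ have bounded volume.*

*(2) $\mathcal K_n$ is contained in the union of a finite set and finitely many twist families.*

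*(3) Only finitely many knots in $\mathcal K_n$ have a non-integral small Seifert fibered surgery.*

*(4) With finitely many exceptions, each knot in $\mathcal K_n$ is an Eudave-Muñoz knot, and its non-integral exceptional surgery is the half-integral toroidal one.*

This falls short of the full conjecture, since we do not show that the finite set in (3) is empty.

The proof compares two estimates for a singular surface $S$ supplied by the surgery. Gabai's sutured manifold theory [Ga] shows that $S$ must meet any split link of geodesics at least $|\chi(S)|$ times. The method here is that of Scharlemann [Sc1], extended to singular surfaces by Lackenby [La1]; Wu [Wu] obtained related results with essential laminations. On the other hand, bridge spheres give a sweepout of bounded area. In a geometric limit, this produces a split link of geodesics that $S$ meets rarely, unless the knots lie in one twist family. The area arguments adapt ideas of Bachman–Cooper–White [BCW], and of Otal, Souto and Breslin (see [Br]). Twist families are treated separately in Section 5.

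## 2. Singular surfaces and sutured manifolds

Write $M=S^3-K$, with its hyperbolic metric. Let $E(K)$ be the exterior of $K$, and let $T=\partial E(K)$.

A *reduced surface* is a map $f:(S,\partial S)\to(E(K),T)$ of a compact connected orientable surface with $\chi(S)<0$, such that

- every boundary curve is homotopically nontrivial in $T$, and
- no arc joining two different components of $\partial S$ is mapped to a path homotopic rel endpoints into $T$.

Put $m(S)=\sum_j|f(\partial_jS)\cdot\mu|$, summed over the boundary curves. These notions are invariant under homotopy of maps of pairs. The surfaces in the next lemma are like those used for the 6-theorem [Ag, La2].

**Lemma 2.1.** *If $K$ has a non-integral exceptional surgery, then there is a reduced surface with $m(S)\ge2|\chi(S)|$.*

*Proof.* Let $Y=K(\alpha)$ be the surgered manifold. It is irreducible [GL1], so $\pi_1Y$ contains $\mathbb Z^2$ or is finite.

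In the first case, consider maps into $(E(K),T)$ of a torus with $b$ holes, sending each boundary curve to a nonzero multiple of $\alpha$. We require that filling the holes in the surgery solid torus gives a $\pi_1$-injective map of the torus to $Y$. Such maps exist by transversality. Choose one with $b$ minimal. Then $b\geq1$, since every $\mathbb Z^2$ in $\pi_1E(K)$ is peripheral and so has cyclic image in $\pi_1Y$.

Suppose an arc joining two boundary curves is homotopic into $T$. Homotope it into $T$ and delete a neighborhood of it. This merges two holes into one, which we fill inside $T$ if its boundary is trivial. That contradicts minimality. So the surface is reduced, and $m(S)\ge2b=2|\chi(S)|$.

In the second case, a power of the surgery core bounds a singular disk. Hence there is a planar surface with one boundary curve mapped to a class that is not a multiple of $\alpha$, and $b$ others mapped to nonzero multiples of $\alpha$. Choose $b$ minimal. As before, no arc between different boundary curves is homotopic into $T$. Since $T$ is incompressible and $\pi_1T$ is malnormal, $b\geq2$. Now $m(S)\ge2b>2|\chi(S)|$. ∎

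We use the following result, established in the proof of [Ga, Theorem 1.8]. See also [Wu, Theorem 3.1].

**Theorem 2.2** (Gabai). *Let $N$ be a compact orientable hyperbolic manifold bounded by tori, and let $T$ be one of them. Let $\Sigma_1$ be a norm minimizing surface representing a nonzero class in $H_2(N,\partial N-T)$. Then there are taut sutured manifold decompositions*
$$N=(N_0,\gamma_0)\overset{\Sigma_1}{\rightsquigarrow}(N_1,\gamma_1)\rightsquigarrow\cdots\overset{\Sigma_k}{\rightsquigarrow}(N_k,\gamma_k)$$
*along surfaces disjoint from $T$, such that $(N_k,\gamma_k)$ is the union of a product sutured manifold and a collar $T\times I$. Here $T=T\times0$, and $T\times1$ carries at least two parallel essential sutures, of some slope $\sigma$. For every slope $\beta\neq\sigma$ on $T$, the filling $N(\beta)$ is irreducible and $\Sigma_1$ is norm minimizing in it.*

Call a link $J$ of disjoint simple closed geodesics in $M$ *degenerate* if either

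- $J$ has two components and is split in $S^3$, or
- $J$ is an unknot having linking number zero with $K$.

The next inequality is a version of one in [La1]. We include a proof because our surfaces may have boundary curves of different slopes.

**Proposition 2.3.** *If $J$ is degenerate and $f:S\to E(K)$ is a reduced surface transverse to $J$, then*
$$m(S)\le|\chi(S)|+|f^{-1}(J)|.$$

*Proof.* The exterior $N$ of $K\cup J$ is hyperbolic [Ko]. Some nonzero relative class in the exterior of $J$ has intersection number zero with $K$, so $H_2(N,\partial N-T)\ne0$. Apply Theorem 2.2. The filling $N(\mu)$ is reducible, or is a solid torus, in which $\Sigma_1$ cannot be norm minimizing. Hence $\sigma=\mu$.

As in [Sc1], we draw sutures as curves and count the tori of $\partial N-T$ as part of $R_+$. We omit any decompositions inside product balls. Then no curve of $\partial\Sigma_{i+1}$ bounds a disk in $R(\gamma_i)$, and no component of $\Sigma_{i+1}$ is a disk with boundary in $R(\gamma_i)$.

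Call a map $h:(P,\partial P)\to(N_i,\partial N_i)$ of a compact orientable surface, transverse to $\gamma_i$, *admissible* if:

(a) the part of $\partial P$ mapped to $T$ is $f|\partial S$;

(b) no arc joining two of these curves is homotopic into $T$ in $E(K)$;

(c) no component of $P$ is a sphere, or a disk missing $\gamma_i$.

Its index is $I(P)=|h^{-1}(\gamma_i)|-2\chi(P)$. By (c), every component has nonnegative index. Removing disks around $f^{-1}(J)$ from $S$ gives an admissible surface in $N_0$ of index $2(|\chi(S)|+|f^{-1}(J)|)$.

We claim that an admissible surface in $N_i$ gives one in $N_{i+1}$ of no larger index. Write $\Sigma=\Sigma_{i+1}$. Among admissible surfaces in $N_i$ of no larger index that are transverse to $\Sigma$, choose $P$ to minimize first the number of points of $h^{-1}(\partial\Sigma)$, and then the number of circles of $h^{-1}(\Sigma)$. Cut $P$ along $h^{-1}(\Sigma)$. Each arc raises $\chi$ by one and adds two suture crossings, so the index is unchanged. Conditions (a) and (b) persist.

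Suppose that some piece $D$ is a disk missing $\gamma_{i+1}$, say with boundary in $R_+(\gamma_{i+1})$. That surface is the union of a copy $\Sigma_+$ of $\Sigma$ and the surface $R^0$ obtained by cutting $R_+(\gamma_i)$ along $\partial\Sigma$. The two meet in a 1-manifold $\Lambda$, none of whose circles bounds a disk on either side. By tautness, $\partial D$ is null-homotopic in $R_+(\gamma_{i+1})$.

If $\partial D$ misses $\Lambda$, then by (c) it lies in $\Sigma_+$, and it is null-homotopic there. Replace $D$ by a singular disk in $\Sigma$ and push it across $\Sigma$. This removes a circle of intersection, contradicting minimality.

If $\partial D$ meets $\Lambda$, an outermost arc in the null-homotopy gives a subarc $\delta$ of $\partial D$ that is homotopic into $\Lambda$ within $R^0$ or within $\Sigma_+$.

- In the first case, a homotopy of $\partial P$ in $R_+(\gamma_i)$ removes two points of $h^{-1}(\partial\Sigma)$.
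- In the second case, cut $P$ along $\delta$ and push the two copies of $\delta$ into $R_+(\gamma_i)$, on the two sides of $\partial\Sigma$. This removes two points of $h^{-1}(\partial\Sigma)$ and lowers the index by $2$. By (c) it creates at most one disk missing the sutures. Discarding that disk raises the index by $2$.

Either case contradicts minimality, and the claim follows.

We end with an admissible surface in $N_k$. By (b), the curves $\partial_jS$ lie in distinct components, each mapped into $T\times I$. The remaining boundary of such a component lies on $T\times1$ and is homologous to $\pm f(\partial_jS)\neq0$. So the component has $\chi\le0$, and it crosses the sutures at least $2|f(\partial_jS)\cdot\mu|$ times. The total index is therefore at least $2m(S)$. ∎

## 3. Sweepouts of bounded area

A *tube* is an embedded metric neighborhood of a simple closed geodesic. Areas of maps are counted with multiplicity.

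**Lemma 3.1.** *Let $V$ be a tube of radius $R$ about $c$.*

*(1) If a map $(Z,\partial Z)\to(V,\partial V)$ of a compact oriented surface has algebraic intersection number $w$ with $c$, its area is at least $2\pi|w|(\cosh R-1)$.*

*(2) Suppose a compact orientable surface is mapped to $M$ with its boundary outside $V$, and has area $a$ in $V$. After a homotopy supported in $V$, it meets $c$ transversely in at most $a/\big(2\pi(\cosh R-1)\big)$ points.*

*Proof.* In cylindrical coordinates $(r,\theta,z)$, the form $(\cosh r-1)\,d\theta$ is well defined on $V$. Its differential $\sinh r\,dr\wedge d\theta$ has norm one. The cycle $\partial Z$ is homologous in $\partial V$ to $w$ meridians, so Stokes' theorem gives (1).

For (2), shrink $V$ by an arbitrarily small amount to make its boundary transverse to the map. On each component of the preimage of $V=D^2\times S^1$, the $D^2$ coordinate of the map has some degree $w$. By Hopf's theorem it is homotopic rel boundary to a map with exactly $|w|$ preimages of the center. Now sum (1) over the components. ∎

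Let $C$ be a cusp neighborhood in $M$, and take $E(K)=M-\operatorname{Int}C$. A map from a triangulated space to $M$ can be *straightened* rel vertices, so that each simplex is mapped projectively to a geodesic simplex. Every affine triangle then goes to a geodesic triangle, of area less than $\pi$. Simplices mapped into $C$ stay in $C$, since horoballs are convex.

**Corollary 3.2.** *If $K$ has a non-integral exceptional surgery, there is a measure $a$ on $E(K)$ of total mass at most $5\pi$ with the following property. If the components of a degenerate link have disjoint tubes $W_j$ of radii $r_j$, all disjoint from $C$, then*
$$\sum_j\frac{a(W_j)}{2\pi(\cosh r_j-1)}\ge1 .$$

*Proof.* Take $S$ from Lemma 2.1, and triangulate it with one vertex on each boundary curve. The number of triangles is $2|\chi(S)|+|\partial S|\le5|\chi(S)|$. Straighten it, and retract the part in $C$ to $T$. Let $a$ be its area measure in the interior of $E(K)$, divided by $|\chi(S)|$. By Proposition 2.3, every surface homotopic to $S$ and transverse to the link meets the link at least $|\chi(S)|$ times. Apply Lemma 3.1(2). ∎

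For the rest of this section, $K$ has bridge number at most $n$.

**Lemma 3.3.** *There is a constant $A=A(n)$ with the following property. For any cusp neighborhood $C$, there are a compact planar surface $Q$, a finite graph $G\subset M$, and a smooth map $F:Q\times[0,1]\to M$ such that:*

*(1) each $f_t=F(\cdot,t)$ has area less than $A$ and sends $\partial Q$ into $C$, to meridians of $K$;*

*(2) $f_0$ and $f_1$ have image in $C\cup G$;*

*(3) $F$ has degree $\pm1$ over $M-(C\cup G)$.*

*Proof.* A bridge sphere splits $E(K)$ along a sphere $Q$ with $2n$ holes into two copies of the exterior $H$ of the trivial $n$-string tangle. Fix a triangulation of $H$ with one vertex on each component of $\partial Q$ and no other vertices on $Q$. Fix also a piecewise linear sweepout of $H$, starting at $Q$ and ending in the union of the annuli around the strings and a graph.

The two triangulations induced on $Q$ are related by flips. So, up to homotopy equivalence of pairs, $(E(K),T)$ is obtained from two copies of $H$ by layering one tetrahedron for each flip. Sweep across these tetrahedra one at a time. Every level of the resulting sweepout is made of a number of affine triangles bounded in terms of $n$ alone. Straighten the map from this complex to $M$. The levels then have bounded area, and smoothing changes their areas by an arbitrarily small amount. ∎

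**Lemma 3.4.** *Let $c$ have a tube $V$ of radius $R$, disjoint from $C$, with $2\pi(\cosh R-1)>A$. Then $c$ is unknotted in $S^3$.*

*Moreover, there is a measure $d$ on $M$ of mass at most $A$ with the following property. If a geodesic $c'$ has a tube $W$ of radius $r$, disjoint from $V\cup C$, and $d(W)<2\pi(\cosh r-1)$, then $c\cup c'$ is split.*

*Proof.* Move $G$ off $V$; this does not increase the areas of the levels. After a small perturbation, $\Sigma=F^{-1}(\partial V)$ is a closed surface on which $t$ is a Morse function with distinct critical values. The map $\Sigma\to\partial V$ has degree $\pm1$.

Regular level curves cut $\Sigma$ into disks, annuli and pairs of pants. If all these curves were null-homotopic in $\partial V$, the map would factor through a graph up to homotopy, and would have degree zero. So for some regular $t$, a curve of $f_t^{-1}(\partial V)$ is essential in $\partial V$.

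Choose such a curve innermost on the sphere obtained by capping off $Q$. Let $D$ be the adjacent component of $Q$ cut along $f_t^{-1}(\partial V)$, on the innermost side. The other boundary curves of $D$ are meridians of $K$ or are null-homotopic in $\partial V$. If $D$ mapped into $V$, the chosen curve would be a nonzero multiple of the meridian of $V$. Lemma 3.1(1) would then give $D$ area greater than $A$. Hence $D$ maps outside $\operatorname{Int}V$.

Cap off the other boundary curves of $D$, in $C\cup K$ or in $\partial V$. This gives a singular disk in $S^3-\operatorname{Int}V$ whose boundary is essential in $\partial V$. By the loop theorem, $c$ is unknotted.

Let $d$ be the area measure of $f_t|D$. Under the stated hypothesis, Lemma 3.1(2) homotopes the disk off $c'$. The loop theorem then gives a compressing disk for $\partial V$ that misses $c'$, so $c\cup c'$ is split. ∎

**Lemma 3.5.** *For each $\delta\in(0,1)$ there is $R=R(n,\delta)$ such that every point of $M$ is within distance $R$ of a point of injectivity radius less than $\delta$.*

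*Proof.* Choose $r_0>3$ with $4\pi\sinh^2(r_0-3)>A+2$, and put $R=r_0+4A/\delta+4$. Suppose the injectivity radius is at least $\delta$ throughout $B(x,R)$. Take $F$ from Lemma 3.3, with $C$ disjoint from this ball. Let $\omega$ be a 3-form of integral $1$ supported in $B(x,1)$. Since $M$ is noncompact, $\omega=d\beta$ for some 2-form $\beta$.

We first note:

(∗) If a singular sphere in $M$ has area less than $A+2$, and has zero area in $B(x,r_0-2)$, then the integral of $\beta$ over it is zero.

Indeed, lift the sphere to $\mathbb H^3$. Radial projection shows that its winding number is zero about almost every point over $B(x,1)$. Now apply Stokes' theorem.

Let $\rho$ be a smooth function within $1$ of the distance from $x$, with $|\nabla\rho|\le2$. Call $r\in[r_0,R-3]$ *good for $t$* if it is a regular value of $\rho f_t$, and the curves $\{\rho f_t=r\}$ have images of total length less than $\delta$. By the coarea formula, every $t$ has a good value.

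For a good value, these curves are null-homotopic. We cap them off with geodesic cones of diameter less than $1$ and total area less than $1$. Since $Q$ is planar, this turns $\{\rho f_t\le r\}$ into a union of singular spheres. Let $u(t)$ be the integral of $\beta$ over them.

The number $u(t)$ does not depend on the good value. For if $r<r'$ are both good, the capped components of $\{r\le\rho f_t\le r'\}$ are spheres to which (∗) applies.

A value good for $t$ remains good for nearby $t'$. The thin annuli swept out by its level curves, together with their caps, also satisfy (∗). Stokes' theorem therefore gives
$$u(t')-u(t)=\pm\int_{Q\times[t,t']}F^*\omega,$$
with a sign independent of $t$. Hence $|u(1)-u(0)|=1$.

But $f_0$ and $f_1$ have zero area outside $C$, so $u(0)=u(1)=0$ by (∗). This is a contradiction. ∎

## 4. Geometric limits, and the proof of Theorem 1.1(1) and (2)

Let $K_i$ be a sequence in $\mathcal K_n$, with complements $M_i$ and non-integral exceptional slopes $\alpha_i$. By the 6-theorem [Ag, La2], the meridian and $\alpha_i$ have length at most $6$ on the maximal cusp. That cusp thus has boundary area at most $18$ and volume at most $9$.

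Choose cusp neighborhoods $C_i$ on which the injectivity radius tends to zero. Let $a_i$ be the measures of Corollary 3.2.

We will use the following standard fact [Me]. Closed geodesics whose lengths tend to zero have tubes whose radii tend to infinity, and on which the injectivity radius tends uniformly to zero. Such tubes lie in Margulis tubes, so they are disjoint from one another and from $C_i$.

**Lemma 4.1.** *The volumes of the $M_i$ are bounded.*

*Proof.* Suppose they tend to infinity. Suppose first that the closed geodesics of the $M_i$ have lengths bounded below. For small $\delta$, all points of injectivity radius less than $\delta$ then lie in the maximal cusp. Lemma 3.5 gives $\operatorname{vol}M_i\le9e^{2R(n,\delta)}$, a contradiction.

So, after passing to a subsequence, $M_i$ contains a geodesic $c_i$ whose length tends to zero. Let $V_i$ be a tube about it as above, of radius $R_i\to\infty$. Let $d_i$ be the measure given by Lemma 3.4.

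Fix a Margulis constant. Since the volumes tend to infinity, for every $r$ the number of disjoint balls of radius $r$ that can be centered in the thick part of $M_i$ tends to infinity [Th, Chapter 5]. The measures $a_i+d_i$ have mass at most $5\pi+A$. Hence there are thick points $x_i$ and radii $r_i\to\infty$ with
$$(a_i+d_i)\big(B(x_i,r_i)\big)\to0 .$$

Pass to a geometric limit $M_\infty$ of $(M_i,x_i)$. By Lemma 3.5, $M_\infty$ does not contain arbitrarily large embedded balls. Its group therefore has empty domain of discontinuity, so it is neither elementary nor Fuchsian. Adams, Hass and Scott [AHS] proved that every such orientable hyperbolic 3-manifold, finitely generated or not, contains a simple closed geodesic.

Consequently, for large $i$ there is a simple closed geodesic $c_i'$ in $M_i$ with a tube $W_i$ of fixed radius $\eta>0$, contained in a ball of fixed radius about $x_i$. The injectivity radius on $W_i$ is bounded below, so $W_i$ misses $V_i\cup C_i$ for large $i$.

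Since $d_i(W_i)\to0$, Lemma 3.4 shows that $c_i\cup c_i'$ is split. Corollary 3.2 now gives
$$1\le\frac{5\pi}{2\pi(\cosh R_i-1)}+\frac{a_i(W_i)}{2\pi(\cosh\eta-1)} .$$
The right side tends to zero, a contradiction. ∎

**Proposition 4.2.** *Suppose the $K_i$ are distinct. After passing to a subsequence, there is a hyperbolic link $K\cup c$, with $c$ unknotted and $\operatorname{lk}(K,c)\ne0$, such that each $K_i$ is obtained from $K$ by twisting along $c$. The slopes $\alpha_i$ all come from one slope on $\partial E(K)$.*

*Proof.* The $M_i$ include infinitely many distinct manifolds [GL2], and they have bounded volume. By the theorem of Jørgensen and Thurston [Th], we may assume they are fillings of one hyperbolic manifold $N$ along $k\ge1$ of its $k+1$ cusps. The filling slopes go to infinity, and the cores are geodesics whose lengths tend to zero. The shapes of the unfilled cusps converge, and the meridians and the $\alpha_i$ have bounded length. So we may assume that these are fixed slopes $\mu$ and $\alpha$ on $N$.

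Suppose $k\geq2$. Two of the cores have disjoint tubes with radii tending to infinity. For large $i$ they form a split link, by Lemma 3.4. This contradicts Corollary 3.2. Hence $k=1$.

The single core is unknotted for large $i$, by Lemma 3.4. Its linking number with $K_i$ is nonzero, by Corollary 3.2. Thus $N(\mu)$ is a solid torus. Its fillings that give $S^3$ differ by twists along its meridian disk. ∎

Lemma 4.1 proves part (1) of Theorem 1.1. For part (2), enumerate all twist families, of which there are countably many. If (2) failed, there would be distinct knots $K_i\in\mathcal K_n$ with $K_i$ in none of the first $i$ families. This contradicts Proposition 4.2.

## 5. Surgery on twist families, and the final proof

We need one result on twist families. The *wrapping number* of $K$ about an unknot $c$ is the least number of points in which $K$ meets a disk bounded by $c$. A fibered knot is *tight* if its open book supports the tight contact structure on $S^3$.

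**Theorem 5.1** (Baker–Motegi [BM]). *Suppose the twist family of $K$ along $c$, or its mirror family, contains infinitely many tight fibered knots. Then the wrapping number of $K$ about $c$ equals $|\operatorname{lk}(K,c)|$.*

A nontrivial knot with a nontrivial L-space surgery is tight fibered, up to mirror image [OS, Ni, He].

**Proposition 5.2.** *Let $K\cup c$ be a hyperbolic link with $c$ unknotted and $w=|\operatorname{lk}(K,c)|\ne0$. Let $\alpha$ be a slope on $\partial E(K)$ with $\Delta=\Delta(\alpha,\mu)\ge2$. Then surgery along $\alpha$ is small Seifert fibered for only finitely many twistings of $K$ along $c$.*

*Proof.* Let $N$ be the link exterior, and let $T'$ be the boundary torus at $c$. Put $X=N(\mu)$ and $X'=N(\alpha)$. Then $X$ is a solid torus; let $\lambda$ be the slope on $T'$ that bounds a disk in $X$. The twistings are the fillings along slopes $s$ with $\Delta(s,\lambda)=1$.

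Suppose $X'(s)$ is small Seifert fibered for infinitely many such $s$. These manifolds have finite first homology, because a non-integral slope is nonzero. So they contain no incompressible torus.

*Step 1. $X'$ is irreducible and toroidal.* A knot in a solid torus with irreducible exterior and a reducing surgery is cabled [Sc2]. So $X'$ is irreducible. It is not hyperbolic, since it has infinitely many non-hyperbolic fillings.

If $X'$ were atoroidal, it would be Seifert fibered over a disk with at most two singular fibers. We then argue as in [MM]. For infinitely many slopes $s'$ on $T'$, both $X(s')$ and $X'(s')$ have cyclic fundamental group, and $N(s')$ is hyperbolic. This contradicts the cyclic surgery theorem [CGLS].

*Step 2. $X'(\lambda)$ is irreducible, and its first homology has order $\Delta w^2$.* The manifold $N(\lambda)$ is the exterior of a knot of winding number $w\neq0$ in $X(\lambda)=S^1\times S^2$, so it is irreducible. Two reducible fillings of an irreducible manifold are at distance at most one [GL3]. Hence $X'(\lambda)$ is irreducible.

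The group $H_1(N(\lambda))$ is generated by $\mu$ and the class $h$ of the $S^1$ factor, with the single relation $w\mu=0$. A longitude of the knot represents $wh$ modulo $\mu$, so $\alpha$ represents $\pm\Delta wh$ modulo $\mu$. Thus $|H_1(X'(\lambda))|=\Delta w^2$.

*Step 3. $X'$ is the union of a cable space and a torus knot exterior.* Let $\Sigma$ be the piece of the torus decomposition of $X'$ that contains $T'$. Suppose $\Sigma$ is hyperbolic, or is Seifert fibered with fiber slope different from $\lambda$. In the latter case, the distance from $s$ to the fiber slope tends to infinity. In both cases $X'(s)$ is toroidal for all but finitely many $s$. So $\Sigma$ is Seifert fibered with fiber slope $\lambda$.

If $\Sigma=X'$, filling along the fiber gives a connected sum of lens spaces, one for each singular fiber, and possibly copies of $S^1\times S^2$. As $X'$ is toroidal, there are at least three lens space summands or there is an $S^1\times S^2$ summand. This contradicts Step 2.

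So $\Sigma\neq X'$. Since $X'(s)$ is atoroidal, $\Sigma(s)$ must be a solid torus. Thus $\Sigma$ is a cable space, with a singular fiber of some order $q\ge2$. Write $X'=\Sigma\cup X_0$, and let $\phi$ be the fiber slope of $\Sigma$ on $\partial X_0$. Then $X'(\lambda)$ is the connected sum of $X_0(\phi)$ and a lens space of order $q$. By Step 2, $X_0(\phi)=S^3$, and $X'(\lambda)$ is a lens space of order
$$q=\Delta w^2 .$$

Hence $X_0$ is the exterior of a nontrivial knot $L$ with meridian $\phi$. Moreover $X'(s)=L(u/q)$, where $u$ changes by $\pm q^2$ with each twist [Go1]. Infinitely many of these surgeries are atoroidal and non-hyperbolic, so $L$ is not hyperbolic. Nor is $L$ a satellite. Indeed, the piece of $X_0$ containing $\partial X_0$ would be hyperbolic or Seifert fibered. For all but finitely many $u$, the slope $u/q$ would be a hyperbolic filling slope of that piece, or at distance at least two from its fiber, and $L(u/q)$ would be toroidal. So $L$ is a torus knot.

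*Step 4. The contradiction.* For all large $u$ of one sign, $L(u/q)$ is an L-space. So infinitely many knots of the twist family have L-space surgeries. By Theorem 5.1, $K$ meets some meridian disk $D$ of $X$ in exactly $w$ points, all of the same sign. Since $N$ is anannular, $w\ge2$.

Let $B$ be an essential annulus in $X'$ with both boundary curves of slope $\lambda$; the cable space contains one. Choose $B$ to meet the surgery core minimally. It does meet the core, since $N$ is anannular. The surfaces $D\cap N$ and $B\cap N$ are essential. Arrange that $\partial D\cap\partial B=\emptyset$ and that the surfaces intersect minimally. Let $\Gamma$ be the usual labeled intersection graph in $D$ [CGLS, §2.5].

The $w$ vertices of $\Gamma$ are all parallel, and no edge reaches $\partial D$. By the parity rule, the two ends of an edge have different labels. Fix a label $x$, and repeatedly leave a vertex along an edge labeled $x$ there. This produces a great $x$-cycle, so $\Gamma$ contains a Scharlemann cycle [CGLS, Lemma 2.6.2], of some length $\ell\ge2$.

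The $\ell$ corners of its face all lie in one of the annuli into which $B$ cuts $\partial E(K)$. Each vertex crosses that annulus exactly $\Delta$ times. Therefore $\ell\le\Delta w$.

In $X'(\lambda)$, the annulus $B$ caps off to a sphere. This sphere, the corresponding piece of the surgery solid torus, and the face of the Scharlemann cycle give a lens space summand of order $\ell$. Since $X'(\lambda)$ is a lens space of order $\Delta w^2$, we get
$$\Delta w^2=\ell\le\Delta w ,$$
contrary to $w\ge2$. ∎

*Proof of Theorem 1.1.* Parts (1) and (2) were proved in Section 4. Suppose infinitely many knots in $\mathcal K_n$ had non-integral small Seifert fibered surgeries. By Proposition 4.2, infinitely many of these surgeries would come from one slope on one link satisfying the hypotheses of Proposition 5.2. This is impossible, which proves (3).

For every other knot in $\mathcal K_n$, a non-integral exceptional surgery is irreducible by [GL1] and is not small Seifert fibered, so it is toroidal. Part (4) now follows from [GL4]. ∎

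**Remark 5.3.** The proof uses compactness and gives no explicit list of the finitely many exceptions. For $n=2$ there are none [BW]. The hypothesis that the surgery is non-integral cannot be dropped from (3): by [BW], every hyperbolic twist knot has at least three integral Seifert fibered surgeries.
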